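# Convergence of CM points and Hecke orbits to the Gauss point of the Siegel moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herrero, Menares and Rivera-Letelier determined which sequences of CM points and Hecke orbits on the modular curve over $\mathbb C_p$ converge to the Gauss point. We extend both characterizations to principally polarized abelian varieties of every dimension. For Hecke orbits we treat every starting point and every sequence of indices. For CM points we assume a splitting condition that is automatic for elliptic curves. The main tool is a rigidity theorem for invariant measures on infinite-level Siegel varieties in characteristic $p$.

## 1. Introduction

Fix a prime $p$ and an integer $g\ge1$, and put $N=g(g+1)/2$. Let $v$ be the valuation of $\mathbb C_p$ with $v(p)=1$, let $\mathcal O$ be its valuation ring, and let $k=\overline{\mathbb F}_p$. Let $\mathcal A_g$ be the moduli stack of principally polarized abelian varieties (ppav) of dimension $g$, and $A_g$ its coarse space. Let $X$ be the Berkovich analytification of $A_g\otimes\mathbb C_p$.

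A point of $X$ is *ordinary* if the abelian part of its semistable reduction is ordinary or zero. The *Gauss point* $\xi\in X$ is the unique point reducing to the generic point of $A_g\otimes k$. Convergence of measures always means weak convergence.

If $H\subset A[n]$ is Lagrangian (maximal isotropic), then $A/H$ is again a ppav. For $x=[A]$, let $T_n(x)$ be the law of $A/H$ for uniformly random $H$. For $g=1$ this is the usual normalized Hecke orbit.

### Previous results

Let $g=1$, and let $\bar\delta_D$ be the uniform measure on the CM points of discriminant $D$. The main theorems of [HMR1] are the following.

* **Theorem A of [HMR1].** If $D_j\to-\infty$, then $\bar\delta_{D_j}\to\delta_\xi$ if and only if $v(D_j)\to\infty$ along the supersingular terms.
* **Theorem C of [HMR1].** If $n_j\to\infty$, then $T_{n_j}(x)\to\delta_\xi$ if and only if $x$ is ordinary or $v(n_j)\to\infty$. The bad reduction case is due to Richard [Ri].

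The remaining limit measures were found in [HMR2], and sharp rates for iterates of one correspondence in [HMR3]. Disegni [Di] treated CM points of growing $p$-conductor on Shimura curves. Townsend [To] treated special loci on a curve in $X(1)^2$. All of these concern measures on curves.

In characteristic $p$, Chai [Ch] proved that the full Hecke orbit of an ordinary point of $A_g$ is Zariski dense, and van Hoften [vH] extended this to Hodge type. Lam and Shankar [LS] conjectured that, for a generically ordinary subvariety of positive dimension, the least degree of a hypersurface containing a single prime-to-$p$ Hecke translate tends to infinity with the degree of the correspondence. They proved this for curves with big monodromy. For CM points, Edixhoven and Richard [ER] proved a mod $p$ André–Oort theorem for a product of two modular curves under GRH.

I know of no previous theorem on convergence to $\xi$ for $g\ge2$.

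### New results

A *simple CM point* is a ppav $x=[A]$ over $\overline{\mathbb Q}\subset\mathbb C_p$ for which $K=\operatorname{End}(A)\otimes\mathbb Q$ is a CM field of degree $2g$. Let $\mathbf T_K$ be the torus $\{t\in K^\times:t\bar t\in\mathbb Q^\times\}$. Translating the adelic Tate lattice of $A$ by $\mathbf T_K(\mathbb A_f)$ gives a finite set of ppav, the *packet* of $x$.

Let $\nu_x$ be the uniform measure on the packet. If the CM type is nondegenerate, meaning that the Mumford–Tate group is $\mathbf T_K$, we also allow $\nu_x$ to be the uniform measure on the Galois orbit of $x$ over the reflex field. For any ppav, with Rosati involution $\dagger$, put
$$\Delta(A)=\inf\{\operatorname{Tr}(\phi\phi^\dagger):\phi\in\operatorname{End}(A)\smallsetminus\mathbb Z\}.$$

**Theorem 1 (CM points).** Let $x_j$ be simple CM points with fields $K_j$ and endomorphism rings maximal at $p$, and let $m_j\ge0$ be integers. Assume:

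> (S) There is a finite set of primes, which may contain $p$, such that whenever $x_j$ is ordinary, some $q$ in this set splits completely in $K_j$ and $\operatorname{End}(x_j)$ is maximal at $q$.

Then $T_{p^{m_j}}\nu_{x_j}\to\delta_\xi$ if and only if, along every subsequence on which $m_j$ is bounded, $x_j$ is eventually ordinary and $\Delta(x_j)\to\infty$. If this condition fails, then along a subsequence the supports avoid a fixed neighbourhood of $\xi$.

This contains Theorem A of [HMR1]. For $g=1$, condition (S) always holds with the set $\{p\}$. Write $D=D_0p^{2m}$ with the conductor of $D_0$ prime to $p$, and let $x$ have discriminant $D_0$. Then $\nu_x=\bar\delta_{D_0}$ and $\Delta(x)\asymp|D_0|$, and the class number formula for orders gives $\bar\delta_D\le C\,T_{p^m}\nu_x$ with $C$ absolute.

If $p$ splits completely in $K$, then $x$ is ordinary. We therefore obtain the following.

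**Corollary.** Suppose that $p$ splits completely in every $K_j$ and that $\operatorname{End}(x_j)$ is maximal at $p$. Then $\nu_{x_j}\to\delta_\xi$ if and only if $\Delta(x_j)\to\infty$.

When $\operatorname{End}(x_j)$ is the maximal order, the last condition says that no number field other than $\mathbb Q$ embeds in infinitely many $K_j$.

**Theorem 2 (Hecke orbits).** Let $x\in A_g(\mathbb C_p)$ have any reduction type, and let $n_j\to\infty$. Then
$$T_{n_j}(x)\to\delta_\xi\iff x\text{ is ordinary or }v(n_j)\to\infty .$$
Moreover, if $v(n_j)\to\infty$, then $T_{n_j}(x_j)\to\delta_\xi$ for every sequence $x_j\in A_g(\mathbb C_p)$ with good reduction.

For $g=1$ the equivalence is Theorem C of [HMR1].

Both theorems rest on an argument in characteristic $p$, which also gives the next result. A *Hecke correspondence* is given by one $\mathrm{Sp}_{2g}(\mathbb Z/n)$-orbit of Lagrangian subgroups. Its degree is the size of that orbit.

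**Theorem 3 (equidistribution modulo $p$).** Let $x\in A_g(k)$ be ordinary and let $Z\subsetneq A_g\otimes k$ be closed. If $\tau_j$ are prime-to-$p$ Hecke correspondences with $\deg\tau_j\to\infty$, then the proportion of $\tau_j(x)$ lying in $Z$, counted with multiplicity, tends to $0$.

This proves the Lam–Shankar conjecture for $A_g$, even for points. Indeed, in a projective embedding over $\mathbb F_p$, the space of degree $d$ forms vanishing on $\tau_j(x)$ is defined over a fixed finite field, and there are only finitely many such spaces.

We do not obtain rates, we do not identify limits other than $\delta_\xi$, and we do not remove (S) for $g\ge2$.

### Method

We lift the measures to infinite level at one prime, where their limits are invariant under a large subgroup of a split torus or under a unipotent group. Recurrence, used as in Furstenberg's proof of the Borel density theorem [Fu], shows that this group normalizes the monodromy Lie algebra of almost every point. This forces either extra endomorphisms or genericity.

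Measures on Zariski spaces were used in dynamics by Gignac [Gi]. Our use of self-isogenies of the base point is in the spirit of [Ch].

## 2. Preliminaries

We write $\mathrm{Ta}_\ell$ for Tate modules, and "w.h.p." for "with probability tending to 1". In this section $C$ denotes constants depending only on $g$.

### 2.1. Functions on $X$

The space $X$ is locally compact and second countable. The operators $T_n$ come from finite étale correspondences, so they act continuously on probability measures. They satisfy $T_{nn'}=T_nT_{n'}$ for coprime $n,n'$.

We use the compactifications of Faltings and Chai [FC], and the geometric irreducibility of $\mathcal A_g\otimes\mathbb F_p$. Fix a smooth toroidal compactification. It gives three kinds of continuous functions on $X$.

* The valuation $h\in[0,1]$ of the Hasse invariant, truncated at 1. It vanishes exactly at ordinary points and is invariant under prime-to-$p$ isogenies. At points of good reduction it depends only on the $p$-divisible group.
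* The valuation $b\in[0,\infty)$ of a local equation of the boundary. Its sublevel sets are compact, and it vanishes exactly at points of good reduction.
* The valuation $v_f\in[0,\infty]$ of a *primitive form* $f$, that is, an integral Siegel modular form of level one that is nonzero modulo $p$.

Put $X^\circ=\{h=b=0\}$. The $\mathbb C_p$-points are dense in $X^\circ$.

The Hodge bundle is ample on the minimal compactification, so every non-generic point of $A_g\otimes k$ is a zero of some primitive form. There are countably many such forms. Hence, for a probability measure $\mu$ on $\{b=0\}$,
$$\mu=\delta_\xi\iff \mu\{v_f>\varepsilon\}=0\ \text{ for all primitive }f\text{ and all }\varepsilon>0. \tag{1}$$

### 2.2. Random Lagrangians

Let $H\subset A[\ell^m]$ be Lagrangian, with $\ell$ a prime invertible in the base field. There is a symplectic basis $(e_i,f_i)$ of $\mathrm{Ta}_\ell A$ such that $\mathrm{Ta}_\ell(A/H)$ has basis
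$$\ell^{-a_i}e_i,\quad \ell^{a_i-m}f_i,\qquad 0\le a_1\le\dots\le a_g\le m/2. \tag{2}$$
The *type* $a=(a_i)$ determines the symplectic orbit of $H$. Put $|a|=\sum a_i$. By the degree formula for double cosets [Gr, §7], the number of $H$ of type $a$ is
$$\theta\,\ell^{\sum_i(g+1-i)(m-2a_i)},\qquad 1\le\theta\le1+C/\ell. \tag{3}$$

**Lemma 4.** Let $H$ be a uniformly random Lagrangian in $(\mathbb Z/n)^{2g}$, and let $L$ be a fixed free Lagrangian.

(a) If $n=\ell^m$, then $\mathbb P(|a|\ge s)\le C2^{-s}$ and $\mathbb P(H\cap L\ne0)\le C/\ell$.

(b) $\mathbb E|H\cap L|=n^{o(1)}$ as $n\to\infty$.

(c) If $\ell^t\mid n$, then $T_n(x)\le C\,T_{\ell^t}T_{n/\ell^t}(x)$ for all $x$.

*Proof.* The primary parts of $H$ are independent, so take $n=\ell^m$.

By (3), the number of Lagrangians lies between $\ell^{mN}$ and $(1+C/\ell)\ell^{mN}$, and type $a$ has probability at most $C\ell^{-2|a|}$. Exactly $\ell^{mN}$ Lagrangians are complementary to $L$. This proves (a).

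For $1\le s\le m$, the symplectic group is transitive on the elements of order $\ell^s$, and there are at least $\ell^{2gs}/2$ of them. At most $\ell^{gs}$ lie in $L$, and at most $\ell^{gs+|a|}$ lie in $H$. So the expectation of $|H\cap L|$ given the type is at most $1+2m\ell^{|a|}$. Summing over types gives $\mathbb E|H\cap L|\le C(m+1)$. Multiplying over primes and using the divisor bound proves (b).

By (2), $H$ contains a Lagrangian $H'$ of $A[\ell^{m-t}]$, and then $H/H'$ is Lagrangian in $(A/H')[\ell^t]$. Together with the count of Lagrangians, this proves (c). ∎

### 2.3. Degenerations

We recall Raynaud uniformization ([BL], [FC, Ch. II–III]). A ppav over $\mathbb C_p$ is a quotient $A=\tilde A/Y$. Here $\tilde A$ is an extension of a ppav $B$ with good reduction by a torus $\mathbb T$ of rank $r$, and the polarization identifies the lattice $Y$ with the character group of $\mathbb T$.

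After choosing a basis of $Y$, the variety $A$ is described by a triple $(B,c,\tau)$. We have $c\in B(\mathcal O)^r$. The symmetric family $\tau=(\tau_{ij})$ consists of nonzero elements of the fibres of the inverse Poincaré bundle at $(c_i,c_j)$, and the form $\beta=(v(\tau_{ij}))$ on $Y$ is positive definite. Every such triple occurs, and isogenies correspond to morphisms of these data.

In $A[n]$, the subgroup $\mathbb T[n]$ is free and isotropic. Its orthogonal is $\tilde A[n]$, and $A[n]/\tilde A[n]=n^{-1}Y/Y$. Hence, for $A'=A/H$ with $H$ Lagrangian in $A[n]$,
$$Y\subset Y'\subset n^{-1}Y,\qquad [n^{-1}Y:Y']=|H\cap\mathbb T|,\qquad \beta'=n\beta\ \text{ on }Y\otimes\mathbb Q. \tag{4}$$

**Lemma 5.** For fixed $x\in A_g(\mathbb C_p)$, the function $b$ tends to 0 in probability under $T_n(x)$ as $n\to\infty$. In particular these measures are tight, and their limits are supported on $\{b=0\}$.

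*Proof.* Write $\beta=\sum\rho_s\beta_s$, where $\rho_s>0$ and the $\beta_s$ are the primitive generators of a cone of the toroidal decomposition. Then $b(A)=\sum\rho_s$. Each $\beta_s$ is a nonzero, positive semidefinite, integral form. So $b(A)\le\sum_i\beta(y_i,y_i)$ for any linearly independent $y_1,\dots,y_r\in Y$.

Apply this bound to $A/H$. With $d=|H\cap\mathbb T|$, formula (4) gives $(d/n)Y\subset Y'$, so $b(A/H)=O_x(d^2/n)$. By Lemma 4(b), $d\le n^{1/4}$ w.h.p. ∎

## 3. Measure rigidity in characteristic $p$

Let $S$ be the countable set of scheme-theoretic points of the ordinary locus of $A_g\otimes\mathbb F_p$. For a prime $q$ we define a tower over it.

* If $q\ne p$, put $\mathbf G=\mathrm{GSp}_{2g}$. The tower classifies ordinary ppav with a symplectic similitude $\eta:\mathbb Z_q^{2g}\cong\mathrm{Ta}_qA$.
* If $q=p$, put $\mathbf G=\mathrm{GL}_g$. The tower is the Igusa tower, classifying trivializations $\eta:\mathbb Z_p^g\cong\mathrm{Ta}_pA$ of the étale Tate module.

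Let $S_q$ be the set of points of the tower with the **constructible topology**. It is compact and metrizable. The fibres of $\pi:S_q\to S$ are the $\mathbf G(\mathbb Z_q)$-orbits. Preimages of Zariski closed subsets of $S$ are open and closed.

The group $\mathbf G(\mathbb Q_q)$ acts on $S_q$ on the right by homeomorphisms. The element $\gamma$ replaces $A$ by the $q$-power quasi-isogenous ppav whose Tate lattice has basis $\eta\gamma$. For $q=p$ the quasi-isogeny is required to preserve the polarization. In that case the action is defined on the perfection of the tower, where the connected–étale sequence splits [CS, §4.3].

Let $\mathbb D\cong(\mathbb Q_q^\times)^g$ be the diagonal torus of $\mathrm{Sp}_{2g}(\mathbb Q_q)$ if $q\neq p$, and of $\mathrm{GL}_g(\mathbb Q_p)$ if $q=p$. Let $V$ be the standard representation of $\mathbf G$ over $\mathbb Q_q$. For $q\ne p$, identify $\mathfrak{sp}(V)$ with $\mathrm{Sym}^2V$ by
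$$(ww')(x)=\langle w,x\rangle w'+\langle w',x\rangle w,$$
and put $U=\exp\big(\sum_{i=1}^g\mathbb Q_q\,e_1e_i\big)$.

**Proposition 6.** Let $\mu$ be a Borel probability measure on $S_q$.

(a) Suppose that $\mu$ is invariant under a cocompact subgroup $\Gamma\subset\mathbb D$, of finite index if $q=p$. Then for almost every $z$, either $\pi(z)$ is the generic point or the geometric endomorphism ring $\operatorname{End}(A_z)$ is larger than $\mathbb Z$.

(b) Suppose that $q\ne p$ and that $\mu$ is $U$-invariant. Then $\pi(z)$ is the generic point for almost every $z$.

For $z=(A,\eta)$, choose a model of $A$ over a finitely generated field. Let $\mathfrak g(z)\subset\operatorname{Lie}\mathbf G$ be the Lie algebra of the image of Galois acting on $\mathrm{Ta}_qA$, written in the basis $\eta$. It is independent of the model, and $\mathfrak g(z\gamma)=\gamma^{-1}\mathfrak g(z)\gamma$. The map $z\mapsto\mathfrak g(z)$ is continuous on each of the countably many fibres of $\pi$, so it is Borel. We need two known facts.

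**(M1)** If $q\ne p$, then $\mathfrak g(z)$ acts semisimply on $V$, with commutant $\operatorname{End}(A_z)\otimes\mathbb Q_q$. This is the theorem of Tate, Zarhin and Mori; see [Za].

**(M2)** If $q=p$ and $\operatorname{End}(A_z)=\mathbb Z$, then $\mathfrak g(z)$ acts irreducibly on $V$.

Here is how (M2) follows from D'Addezio's work. A $\mathfrak g(z)$-stable subspace is Galois stable after a finite extension. Spread $A$ out to an ordinary abelian scheme over a smooth variety with that function field. Its $F$-isocrystal $\mathcal M$ comes from a semisimple overconvergent one (see the proof of [DA, Thm. 5.1.6]). By de Jong [dJ], $\operatorname{End}(\mathcal M)=\operatorname{End}(A)\otimes\mathbb Q_p=\mathbb Q_p$, so the overconvergent object is irreducible. By [DA, Thm. 1.2.2], a subobject $\mathcal N\subset\mathcal M$ has the same minimal-slope part as the smallest overconvergent subobject containing it. Thus the unit-root part of $\mathcal M$ is irreducible. It corresponds to the dual of $V$.

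*Proof of Proposition 6.*

**Step 1: almost every $\mathfrak g(z)$ is normalized by $\mathbb D$ in case (a), and by $U$ in case (b).**

Push $\mu$ forward by $\mathfrak g$ to the union of the projective spaces $\mathbb P(\bigwedge^d\operatorname{Lie}\mathbf G)$.

In case (a), choose $\gamma\in\Gamma$ on which distinct weights of $\mathbb D$ in these exterior powers have distinct absolute values. Every forward $\gamma$-orbit converges to a $\mathbb D$-fixed point. By Poincaré recurrence, almost every point is therefore $\mathbb D$-fixed.

In case (b), let $E$ be the nilpotent operator induced by some $e_1e_i$. For $s\ge1$, let $Q$ be a compact subset of $\{[w]:E^sw\ne0=E^{s+1}w\}$. As $|t|\to\infty$, the sets $\exp(tE)Q$ approach uniformly the closed set $\mathbb P(\ker E)$, which is disjoint from $Q$. So $Q$ has infinitely many pairwise disjoint translates and is null. Hence almost every point lies in $\mathbb P(\ker E)$.

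**Step 2: for such $z$, we have $\mathfrak g:=\mathfrak g(z)=\operatorname{Lie}\mathbf G$, provided in case (a) that $\operatorname{End}(A_z)=\mathbb Z$.**

In case (a), $\mathfrak g$ is irreducible by (M1) or (M2). It is the sum of its diagonal part and some root spaces. For distinct weights $\chi,\chi'$ of $V$, draw an arrow $\chi\to\chi'$ if $\chi'-\chi$ is a root occurring in $\mathfrak g$. The roots of $\mathbf G$ are exactly the differences of distinct weights. Taking brackets therefore shows that $\chi\to\chi'\to\chi''$ implies $\chi\to\chi''$ whenever $\chi\ne\chi''$. By irreducibility, every weight can be reached from every other. So $\mathfrak g$ contains all root spaces, and hence the derived algebra of $\operatorname{Lie}\mathbf G$.

In case (b), let $\mathfrak n$ be the normalizer of $\mathfrak g$ in $\mathfrak{sp}(V)$. It contains every $e_1e_i$. An element of $\mathfrak n$ acts on the semisimple algebra $[\mathfrak g,\mathfrak g]$ by an inner derivation. It kills the centre of $\mathfrak g$, since that centre generates a commutative semisimple associative algebra. So $\mathfrak n=[\mathfrak g,\mathfrak g]\oplus\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak g$ in $\mathfrak{sp}(V)$. By (M1), $\mathfrak c$ is the Lie algebra of the reductive group $\{\phi\in\operatorname{End}(A_z)\otimes\mathbb Q_q:\phi\phi^\dagger=1\}$. Thus $V$ is a semisimple $\mathfrak n$-module.

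Suppose that $V=V_1\oplus V_2$ as $\mathfrak n$-modules, with $e_1^2$ acting nontrivially on $V_1$. Applying the operators $e_1e_i$ shows that $V_1$ contains $L=\langle e_1,\dots,e_g\rangle$. These operators map $V_2$ into $L\cap V_2=0$, and their common kernel is $L$. Hence $V_2=0$, and $V$ is irreducible.

The orbit of $e_1$ under the connected algebraic group with Lie algebra $\mathfrak n$ is therefore an irreducible variety spanning $V$. For $w,w'$ in this orbit, $\mathfrak n$ contains, after extension of scalars, the element $[w^2,w'^2]$. This is a nonzero constant times $\langle w,w'\rangle ww'$. Since $\langle w,w'\rangle\neq0$ for a dense set of pairs, $\mathfrak n$ contains all the products $ww'$. So $\mathfrak n=\mathfrak{sp}(V)$.

It follows that $\mathfrak g$ either contains $\mathfrak{sp}(V)$ or consists of scalars. The latter contradicts (M1), because the endomorphism ring of an ordinary abelian variety has rank at most $2g^2$.

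Finally, in both cases the determinant of the Galois representation has infinite image. For $q\ne p$ it is a power of the cyclotomic character. For $q=p$, its value on a Frobenius element is a product of $g$ Weil numbers of complex absolute value greater than 1. This completes Step 2.

**Step 3: atoms, and the case $q\ne p$.**

If $\mathfrak g(z)=\operatorname{Lie}\mathbf G$, then the stabilizer of $z$ is open, since it contains the image of Galois. So the fibre of $\pi$ through $z$ is finite, and there are only countably many such $z$. We may therefore assume that $z$ is an atom of $\mu$. Its orbit under $\Gamma$, respectively $U$, is then finite.

Let $q\ne p$. The stabilizer of $z$ in $\mathrm{Sp}_{2g}(\mathbb Q_q)$ is open and unbounded, so it is the whole group by a theorem of Tits [Pr]. The stabilizer in $\mathbf G(\mathbb Q_q)$ is open and also contains the scalar $q$, so it has finite index. Thus $\pi(z\mathbf G(\mathbb Q_q))$ is a finite set, whose Zariski closure is stable under the $q$-power Hecke correspondences.

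Chai's theorem [Ch] says that the $q$-power Hecke orbit of any ordinary $k$-point is Zariski dense. So this finite set contains the generic point. Hecke correspondences preserve dimension, so $\pi(z)$ is generic.

**Step 4: the case $q=p$.**

Now $z$ is fixed by an open subgroup of $\mathrm{GL}_g(\mathbb Z_p)$. It is also fixed by $p^a=\operatorname{diag}(p^{a_1},\dots,p^{a_g})$ for all $a$ in a finite-index subgroup of $\mathbb Z^g$. Let $Z\subset\mathcal A_g\otimes\mathbb F_p$ be the reduced closure of $\pi(z)$.

Represent $z$ by $(A,\eta)$ over an algebraically closed field $\Omega$. By Serre–Tate theory [Ka], the deformation space of $A$ is the formal torus of symmetric pairings $u:\mathrm{Ta}_pA\times\mathrm{Ta}_pA\to\hat{\mathbb G}_m$. A homomorphism $\phi:A\to A'$ lifts to deformations $u,u'$ exactly when $u(\cdot,\phi^\dagger\cdot)=u'(\phi\,\cdot,\cdot)$. For $e=\{i,j\}$, use the coordinates $t_e=u(\eta e_i,\eta e_j)-1$.

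The completion $W$ of $Z_\Omega$ at $A$ is smooth. Choose a set $\mathcal I$ of indices such that $W$ is a graph
$$t_e=\varphi_e\big((t_c)_{c\in\mathcal I}\big)\qquad(e\notin\mathcal I).$$
Any two representatives of $z$ become isomorphic over a common field extension. So the same $\mathcal I$ works for all of them.

Take $a$ with nonnegative entries such that $zp^a=z$, and put $\alpha_{\{i,j\}}=a_i+a_j$. Let $(A',\eta')=(A,\eta)p^a$. Over $R=\mathcal O(W)$, consider the deformation of $A'$ with coordinates $t_e^{p^{\alpha_e}}$. By the lifting criterion, a $p$-power multiple of the quasi-isogeny $A\to A'$ lifts to a map from the tautological deformation to this one.

The geometric generic fibre of the tautological deformation represents $z$, because there are no specializations within a fibre of $\pi$. So the generic fibre of the new deformation represents $zp^a=z$. As $R$ is a domain, the new deformation lies in $Z$. Write the completion of $Z_\Omega$ at $A'$ as a graph of series $\psi_e$. We obtain
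$$\varphi_e^{\,p^{\alpha_e}}=\psi_e\big((t_c^{\,p^{\alpha_c}})_{c\in\mathcal I}\big).$$

Thus, if $t_c$ occurs with exponent $n$ in a monomial of $\varphi_e$, then $p^{\alpha_c}$ divides $p^{\alpha_e}n$. For $c\ne e$, the linear form $a\mapsto\alpha_c-\alpha_e$ is nonzero and vanishes at $(1,\dots,1)$. So it is unbounded above on the admissible $a$, and $n=0$. Therefore all $\varphi_e$ vanish.

We have shown that $W$ is the subtorus cut out by the characters $e_ie_j\in\mathrm{Sym}^2\mathbb Z_p^g$ with $\{i,j\}\notin\mathcal I$. This holds for every representative of $z$, in particular for $(A,\eta\kappa)$ with $\kappa$ in the open stabilizer. Hence the span of these characters is stable under an open subgroup of $\mathrm{GL}_g(\mathbb Z_p)$.

Since $\mathrm{Sym}^2V$ is irreducible under such a subgroup, $\mathcal I$ is either empty or the set of all indices. In the first case $A$ is defined over $k$, so $\operatorname{End}(A)\ne\mathbb Z$. In the second case $\pi(z)$ is generic. ∎

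## 4. Proof of Theorem 3

Replacing $Z$ by the union of its Galois conjugates, we assume that it is defined over $\mathbb F_p$. We first prove a uniform statement at a fixed prime.

**Lemma 7.** Fix $\ell\ne p$. Let $A_j$ be arbitrary ordinary ppav over $k$. Let $H_j\subset A_j[\ell^{m_j}]$ be a uniformly random Lagrangian of type $a^{(j)}$, where $m_j-2a_1^{(j)}\to\infty$. Then $A_j/H_j\notin Z$ w.h.p.

*Proof.* Lift $A_j$ to $z_j\in S_\ell$, and let $\gamma_j$ be the diagonal matrix given by (2). Let $\mu_j$ be the law of $z_j\kappa\gamma_j$, for Haar-random $\kappa\in\mathrm{Sp}_{2g}(\mathbb Z_\ell)$. It lifts the law of $A_j/H_j$, and it is invariant under $\gamma_j^{-1}\mathrm{Sp}_{2g}(\mathbb Z_\ell)\gamma_j$.

Conjugation by $\gamma_j$ multiplies $e_1e_i$ by $\ell^{m_j-a^{(j)}_1-a^{(j)}_i}$, which tends to 0. So each element of $U$ preserves $\mu_j$ for large $j$. Every limit of the $\mu_j$ is therefore $U$-invariant. By Proposition 6(b), it gives mass zero to the open and closed set $\pi^{-1}(Z)$. ∎

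Now let $x=[A]$, and let $H_j\subset A[n_j]$ be uniform in the orbit defining $\tau_j$. Suppose that along a subsequence $\mathbb P(A/H_j\in Z)$ is bounded below by a positive constant.

Let $\mathbf I$ be a maximal torus of the $\mathbb Q$-group $\{\gamma\in\operatorname{End}(A)\otimes\mathbb Q:\gamma\gamma^\dagger=1\}$. By Tate's theorem, this group becomes over $\mathbb Q_\ell$ the centralizer of Frobenius in $\mathrm{Sp}_{2g}$. So $\mathbf I$ has dimension $g$. Also $\mathbf I(\mathbb R)$ is compact.

Choose a prime $q\ne p$ at which $\mathbf I$ splits. The group $\Gamma=\mathbf I(\mathbb Q)\cap\operatorname{End}(A)[1/q]$ is cocompact in $\mathbf I(\mathbb Q_q)$, because $\mathbf I(\mathbb Q)\backslash\mathbf I(\mathbb A_f)$ is compact.

If the degree of the $q$-part of $\tau_j$ is unbounded, condition on the prime-to-$q$ part of $H_j$. Then (3) and Lemma 7 give a contradiction. So we may assume that the $q$-part is a fixed correspondence. Replacing $Z$ by its preimage under that correspondence, we may assume that $q\nmid n_j$.

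Fix a level structure $\eta$ on $\mathrm{Ta}_qA$, and let $\mu_j$ be the law of $(A/H_j,\eta)$ in $S_q$. An element $\gamma\in\Gamma$ acts symplectically on $A[n_j]$, and
$$(A/H,\eta)\cdot(\eta^{-1}\gamma\eta)\cong(A/\gamma^{-1}H,\eta).$$
So $\mu_j$ is invariant under $\eta^{-1}\Gamma\eta$, and so is any limit $\mu$.

The torus $\eta^{-1}\mathbf I(\mathbb Q_q)\eta$ is conjugate to $\mathbb D$, and the conclusion of Proposition 6(a) is invariant under translation. So that conclusion holds for $\mu$. Since $\mu(\pi^{-1}Z)>0$, the measure $\pi_*\mu$ has an atom $s$ with $d:=\Delta(A_s)<\infty$. By specialization, $\Delta\le d$ on the Zariski closure of $s$, whose preimage is open and closed. Hence $\mathbb P(\Delta(A/H_j)\le d)$ does not tend to 0.

Let $A^{\rm can}$ be the canonical lift of $A$, viewed over $\mathbb C$. Then $A^{\rm can}/H_j$ is the canonical lift of $A/H_j$, and has the same endomorphisms [Ka]. So a positive proportion of $\tau_j(A^{\rm can})$ lies in
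$$\mathcal E_d=\{\Delta\le d\}\subset A_g\otimes\mathbb Q.$$
This is a proper closed subvariety, since endomorphisms of bounded Rosati norm are parametrized by a finite scheme over $\mathcal A_g$. But Hecke correspondences of degree tending to infinity equidistribute every point of $A_g(\mathbb C)$ towards the invariant volume ([COU], [EO, Thm. 1.2]). That volume gives the closed set $\mathcal E_d(\mathbb C)$ mass zero, a contradiction. ∎

**Remark 8.** Theorem 3 extends to any random Lagrangians $H_j\subset A[n_j]$, with $p\nmid n_j$, whose laws are symplectically invariant and whose largest atoms tend to 0. Indeed, by (3), the number of Lagrangians of $A[n]$ lying in orbits of size at most $R$ is bounded independently of $n$. So those orbits carry total mass tending to 0.

## 5. Hecke operators at $p$

**Lemma 9.** If $m_j\to\infty$ and $x_j\in A_g(\mathbb C_p)$ are arbitrary, then $h\to0$ in probability under $T_{p^{m_j}}(x_j)$.

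*Proof.* We use the contraction of the Hodge–Tate period, as in Scholze [Sc]. The Hodge–Tate subspace $W\subset\mathrm{Ta}_pA\otimes\mathbb C_p$ is Lagrangian and is preserved by isogenies.

By [Sc, §III.3, Lemma III.3.8], for every small $\varepsilon>0$ there is a neighbourhood of the $\mathbb Q_p$-points of the Lagrangian Grassmannian over which $h\le\varepsilon$. In particular, there is $\rho>0$ such that $h(A)\le\varepsilon$ whenever, in some symplectic basis of $\mathrm{Ta}_pA$,
$$W=\Big\langle e_i+\sum_{i'} s_{ii'}f_{i'}\Big\rangle_{1\le i\le g} \tag{5}$$
with all $|s_{ii'}|\le\rho$.

We claim that, in a Haar-random symplectic basis, $W$ has the form (5) with $|s_{ii'}|\le R$, with probability tending to 1 as $R\to\infty$, uniformly in $W$.

Normalize the Plücker vector of $W$ to have norm 1. For $\kappa\in\mathrm{Sp}_{2g}(\mathbb Z_p)$, let $F(\kappa)$ be the $e_1\wedge\dots\wedge e_g$ coordinate of $\kappa W$. It suffices to bound the measure of $\{|F|<1/R\}$ uniformly.

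The reduction of $W$ is transverse to some coordinate Lagrangian, so $|F(\kappa_0)|=1$ for some $\kappa_0$. By Hahn–Banach, choose a $\mathbb Q_p$-linear map $l:\mathbb C_p\to\mathbb Q_p$ of norm at most 1 with $l(F(\kappa_0))=1$. Then $|l\circ F|\le|F|$. The function $l\circ F$ lies on the unit sphere of a fixed finite-dimensional $\mathbb Q_p$-space of polynomial functions on $\mathrm{Sp}_{2g}(\mathbb Z_p)$. This sphere is compact, and each of its members vanishes only on a null set. The claim follows.

A random Lagrangian of type $a$ is obtained by applying (2) to a Haar-random basis. Passing to the basis (2) multiplies $s_{ii'}$ by $p^{m-a_i-a_{i'}}$. By Lemma 4(a), $|a|\le m/4$ w.h.p. Hence the new coordinates have absolute value at most $\rho$ w.h.p. ∎

**Lemma 10.** For every prime $\ell$, every primitive form $f$ and every $\varepsilon>0$,
$$\sup_{y\in X^\circ}T_{\ell^t}(y)\{v_f>\varepsilon\}\longrightarrow0\qquad(t\to\infty).$$

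*Proof.* The quantity is lower semicontinuous in $y$, so it suffices to consider $\mathbb C_p$-points $y=[A]$. For $\ell\ne p$, apply Lemmas 4(a) and 7, with $Z$ the zero locus of $f$ modulo $p$. Now let $\ell=p$.

*Reduction to cosets of roots of unity.* Fix $s\ge1$. Let $L\subset A[p^t]$ be the canonical subgroup, that is, the $p^t$-torsion of the formal group. By Lemma 4(b), $|H\cap L|\le p^{t-s}$ w.h.p., uniformly in $A$.

For such $H$, the dual of $\phi:A\to A/H$ kills the canonical subgroup of $(A/H)[p^s]$. Indeed, a point of that subgroup is $\phi(w)$, with $w$ in the formal group and $p^sw\in H\cap L$. So its image $p^tw$ is zero.

The isogenies $\phi$ whose duals have this property are exactly the composites $A\to A_1\to A_1/H_2$ in which the first kernel is Lagrangian in $A[p^{t-s}]$ and $H_2\subset A_1[p^s]$ is a Lagrangian complement of the canonical subgroup. This factorization is unique.

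Fix $A_1$. All the quotients $A_1/H_2$ have the same reduction. Dividing by the canonical subgroup of level $s$ raises Serre–Tate parameters to the power $p^s$ [Ka, §4]. So the parameters $(u_1,\dots,u_N)$ of these quotients run once through a coset of $\mu_{p^s}^N$.

It therefore suffices to show that $v_f>\varepsilon$ on a proportion $O_{f,\varepsilon}(p^{-s})$ of any such coset.

*The estimate on a coset.* Expand $f$ as a power series $F$ with integral coefficients in the variables $t_i=u_i-1$. Its reduction $\bar F$ has order at most a constant $M=M(f)$, since the multiplicities of a divisor on $\mathcal A_g\otimes k$ are bounded.

Consider the substitutions $t_i=t^{c_i}$, where the $c_i$ are powers of $p$ and $c_N=1$. Any nonzero power series stays nonzero under one of them. To see this, take $c_1\gg c_2\gg\dots\gg c_N$; then its lexicographically least monomial is the unique monomial of least weight.

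Moreover, there are finitely many substitutions and an integer $M'\ge1$ such that every series over $k$ of order at most $M$ has order at most $M'$ after one of them. Otherwise, a coefficientwise ultraproduct of counterexamples would be a nonzero series killed by all the substitutions.

Choose such a substitution for $\bar F$. Change coordinates on the torus by $u_i=w_iw_N^{c_i}$ for $i<N$, and $u_N=w_N$. This preserves cosets of $\mu_{p^s}^N$. For fixed $w_1,\dots,w_{N-1}$, the function $F$ is an integral power series in $w_N-1$ whose reduction has order at most $M'$.

By Weierstrass preparation, $v(F)>\varepsilon$ forces $v(w_N-\alpha)>\varepsilon/M'$ for one of at most $M'$ values $\alpha$. Only finitely many $\zeta\in\mu_{p^\infty}$ satisfy $v(\zeta-1)>\varepsilon/M'$. So this happens for only $O_{f,\varepsilon}(1)$ of the $p^s$ values of $w_N$. ∎

## 6. Proof of Theorem 2

**Necessity.** Suppose that $x$ is not ordinary and that $v(n_j)=m$ along a subsequence. The finitely many points in the support of $T_{p^m}(x)$ are not ordinary, so $h$ has a positive lower bound on them. The same bound holds on the support of $T_{n_j}(x)$. Since $h(\xi)=0$, convergence fails.

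**Sufficiency.** By Lemma 5, we may pass to a subsequence converging to a probability measure $\mu$ on $\{b=0\}$. We verify (1), passing to further subsequences freely.

### Case 1: $\operatorname{ord}_\ell(n_j)\to\infty$ for some prime $\ell$, with $\ell=p$ if $x$ is not ordinary

For each $t$, we may assume that $T_{n_j/\ell^t}(x)$ converges to a measure $\mu_t$. By Lemma 5, and by Lemma 9 if $x$ is not ordinary, $\mu_t$ is supported on $X^\circ$. Lemma 4(c) gives $\mu\le C\,T_{\ell^t}\mu_t$. Letting $t\to\infty$ in Lemma 10 gives $\mu\{v_f>\varepsilon\}=0$.

With $\ell=p$, the same argument works for varying points $x_j$ of good reduction, since $\{b=0\}$ is compact and Hecke stable. This proves the last assertion of the theorem.

In the remaining cases, $x$ is ordinary and $\operatorname{ord}_\ell(n_j)$ is bounded for each $\ell$. We may assume that $v(n_j)=m$ is constant. Replacing $x$ by the points of $T_{p^m}(x)$, we may assume that $p\nmid n_j$.

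### Case 2: good reduction

By Remark 8, $v_f=0$ w.h.p. Since $\{v_f>\varepsilon\}$ is open, (1) holds.

### Case 3: bad reduction

Use the notation of §2.3, with $r\ge1$, and write $n=n_j$. Implied constants may depend on $x$ and $f$. The Fourier–Jacobi expansion [FC, Ch. V, §1] reads
$$f(B,c,\tau)=\sum_J f_J(B,c)\,\tau^J .$$
Here $J$ runs over positive semidefinite half-integral $r\times r$ matrices, and $v(\tau^J)=\operatorname{tr}(J\beta)$. The coefficient $f_J$ is an integral section of a line bundle on $\mathcal B^r$, where $\mathcal B\to\mathcal A_{g-r}$ is the universal abelian scheme. By the expansion principle, some $f_{J_0}$ is nonzero modulo $p$.

*(i) Description of a random quotient.* For a random Lagrangian $H\subset A[n]$, write $n=n_1n_2$, where $n_1$ is the part of $n$ supported on the primes dividing $|H\cap\mathbb T|$. Lemma 4(a) gives
$$\mathbb E\log n_1\le C\sum_{\ell\mid n}\frac{\operatorname{ord}_\ell(n)\log\ell}{\ell}=o(\log n),$$
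because each $\operatorname{ord}_\ell(n_j)$ is bounded. So $n_1\le n^{1/(4r+2)}$ w.h.p. We restrict to this event.

Condition on $n_1$ and on $H_1=H[n_1]$, and let $A_1=A/H_1$. By (4), its period lattice has a triangular basis whose coordinates in a fixed basis of $Y$ lie in $[0,1]$, with determinant at least $n_1^{-r}$. Let $(B_1,c_1,\tau_1)$ be the data of $A_1$ in this basis. The eigenvalues of its matrix $\beta_1$ are $O(n_1)$, and their ratios are $O(n_1^{2r})$.

The kernel of $A_1\to A'=A/H$ is uniform among the Lagrangians of $A_1[n_2]$ meeting the torus trivially. Such an isogeny identifies the tori, and so transports our basis of characters. By (4), it is then multiplication by $n_2$ on period lattices. Let $\psi:B_1\to B'$ be the induced isogeny. The conditions for a morphism of degeneration data are
$$\ker\psi\text{ is Lagrangian in }B_1[n_2],\qquad \psi^\dagger(c_i')=c_{1,i},\qquad (\tau'_{ii'})^{n_2}=\tau_{1,ii'}.$$
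Conversely, each solution $(\ker\psi,c',\tau')$ comes from exactly one such kernel. Therefore:

* $\ker\psi$ is uniform;
* given $\psi$, the point $c'$ is uniform in a coset of $(\ker\psi^\dagger)^r$;
* given $\psi$ and $c'$, the family $\tau'$ is uniform in a coset of $\mu_{n_2}^{r(r+1)/2}$.

In these bases, $\beta'=\beta_1/n_2$.

*(ii) The value $f_{J_0}(B',c')$ is a unit w.h.p.* This is clear if $r=g$, so let $r<g$.

We have $B'=B/\bar H$, where $\bar H$ is the image of $H\cap\tilde A[n]$ in $B[n]$. Every symplectic automorphism of $B[n]$ lifts to one of $A[n]$ preserving $\mathbb T[n]$. So the law of $\bar H$ is symplectically invariant. Given $n_1$, its atoms are at most $1/n_2$. By Remark 8, the reduction of $B'$ avoids any given proper closed subset of $A_{g-r}\otimes k$ w.h.p.

Suppose that (ii) fails. There are only countably many closed subsets. So a diagonal argument gives $\epsilon_0>0$, ppav $B_i$ over $k$, and finite subgroups $\Gamma_i\subset B_i(k)$ with the following properties:

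* the $B_i$ eventually leave every proper closed subset;
* $|\Gamma_i|\to\infty$;
* $f_{J_0}$ vanishes on a proportion at least $\epsilon_0$ of some coset of $\Gamma_i^r$.

We apply a stabilizer argument of a kind familiar from model theory. A nonprincipal ultraproduct of the $B_i$ gives a geometric generic ppav $B_\infty$, which is therefore simple. The $\Gamma_i$ give an infinite subgroup $\Gamma_\infty$ of it. Ultralimits of proportions in the chosen cosets define a finitely additive, $\Gamma_\infty^r$-invariant probability measure on the constructible subsets of $B_\infty^r$. The zero locus of $f_{J_0}$ is a proper closed subset of positive measure.

Let $Z'$ be an irreducible closed subset of positive measure and of least dimension. It is a proper subset, and its distinct translates meet in null sets. So a finite-index subgroup of $\Gamma_\infty^r$ stabilizes $Z'$. That subgroup contains a product of infinite subgroups of the simple variety $B_\infty$, so it is Zariski dense. Thus $Z'=B_\infty^r$, a contradiction.

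*(iii) Cancellation is rare.* Fix $(B',c')$ with $f_{J_0}(B',c')$ a unit. The terms of least valuation in the expansion of $f(A')$ satisfy $\operatorname{tr}(J\beta')\le\operatorname{tr}(J_0\beta')$. So the entries of these $J$ are $O(n_1^{2r})$.

Write $\tau'=\tau_0'\zeta$, with $\zeta$ uniform in $\mu_{n_2}^{r(r+1)/2}$. Divide the expansion by a constant of that least valuation and reduce to $k$. The result is a nonzero Laurent polynomial in $\zeta$ with exponents $O(n_1^{2r})$. Since $p\nmid n_2$, the Schwartz–Zippel bound shows that it vanishes with probability $O(n_1^{2r}/n_2)=O(n^{-1/2})$. Hence, w.h.p.,
$$v_f(A')\le\operatorname{tr}(J_0\beta')=O(n_1/n_2)\longrightarrow0 .$$
This verifies (1) and completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1

All points of a packet are isogenous. They have the same endomorphism ring and the same $\Delta$, and each carries an action of $K$ up to isogeny.

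**Necessity.** If the condition fails, then along a subsequence $m_j=m$ is constant, and either $\Delta(x_j)\le d$ or no $x_j$ is ordinary.

In the first case the supports lie in the image of $\mathcal E_d$ under $T_{p^m}$. This is a proper closed subvariety. Its analytification is closed and does not contain $\xi$.

In the second case, recall that a $p$-divisible group over $\mathcal O$ is determined by its Tate module together with its Hodge–Tate subspace [SW, Thm. B]. There are finitely many possible algebras $K_j\otimes\mathbb Q_p$ up to isomorphism. The Tate module is free of rank one over the maximal order, and the Hodge–Tate subspace is one of finitely many $K_j\otimes\mathbb C_p$-submodules. So only finitely many $p$-divisible groups occur in the packets, and hence in their $T_{p^m}$-translates. None is ordinary, so $h$ has a positive lower bound on the supports.

**Sufficiency.** Subsequences with $m_j\to\infty$ are covered by the last assertion of Theorem 2, since CM points have good reduction. So assume that $m_j=m$, that every $x_j$ is ordinary, that $\Delta(x_j)\to\infty$, and that one prime $q$ satisfies (S) for all $j$.

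We have $T_{p^m}\delta_\xi=\delta_\xi$. To see this, take an ordinary $x$, let the prime $\ell$ tend to infinity in $T_{p^m}T_\ell(x)=T_{p^m\ell}(x)$, and apply Theorem 2 to both sides. It therefore suffices to prove that $\nu_{x_j}\to\delta_\xi$. By (1), it is enough to show that the reductions avoid any given proper closed subset of $A_g\otimes\mathbb F_p$ w.h.p.

Let $A$ lie in the support of $\nu_{x_j}$, with reduction $\bar A$. Since $\operatorname{End}(A)$ is maximal at $p$, we have $A[p^\infty]=\prod_{\mathfrak p\mid p}A[\mathfrak p^\infty]$. Each factor has rational Tate module of dimension one over $K_{j,\mathfrak p}$, so it is either connected or étale. Thus the connected–étale sequence splits, and $A$ is the canonical lift of $\bar A$. Consequently
$$\Delta(\bar A)=\Delta(x_j)\longrightarrow\infty. \tag{6}$$

By (S), the module $\mathrm{Ta}_q\bar A$ is a direct sum of eigenlines for $K_j$. Fix an ordering of the eigencharacters, compatible with the symplectic pairing if $q\neq p$. The level structures $\eta$ adapted to these ordered lines form a torsor under a compact torus. Let $\mu_j$ be the law of $(\bar A,\eta)\in S_q$, where $A$ has law $\nu_{x_j}$ and $\eta$ is Haar-random in this torsor.

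In such a basis, the group $\{t\in K_j\otimes\mathbb Q_q:t\bar t=1\}$ is identified with $\mathbb D$. Its action on the packet reduces to the action of $\mathbb D$ on $S_q$. So for packets, $\mu_j$ is $\mathbb D$-invariant.

For Galois orbits, the main theorem of complex multiplication says that Galois acts through the reflex norm with values in $\mathbf T_{K_j}(\mathbb A_f)$. The prime $q$ splits completely in the reflex field. So the image of the reflex norm contains $\chi(\mathbb Q_q^\times)$ for every conjugate $\chi$ of the Hodge cocharacter.

By nondegeneracy, these conjugates span a finite-index subgroup of the cocharacter lattice. Their coordinates lie in $\{0,1\}$, so the index divides an integer $M$ depending only on $g$. Thus in either case $\mu_j$ is invariant under the subgroup of $M$-th powers in $\mathbb D$, which has finite index.

Let $\mu$ be any limit of the $\mu_j$, and let $s\in S$ satisfy $\operatorname{End}(A_s)\ne\mathbb Z$. Then $\Delta$ is bounded on the Zariski closure of $s$. By (6), the open and closed preimage of that closure has $\mu_j$-mass zero for large $j$, and so has $\mu$-mass zero.

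Since $S$ is countable, Proposition 6(a) shows that $\pi_*\mu$ is the Dirac mass at the generic point. Hence $\mu_j(\pi^{-1}Z)\to0$ for every proper closed $Z$, as required. ∎
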